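\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools}
\usepackage[margin=27mm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\cW}{\mathcal W}
\newcommand{\cF}{\mathcal F}
\newcommand{\bp}{\mathbf p}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\newcommand{\tO}{\widetilde O}
\title{The Two-Component Plasma at a Conducting Wall:\\
Exact Surface Tension from an Entropy--Energy Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Let $P(R,z)$ be the logarithm of the grand partition function, per unit
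length, of the planar two-component Coulomb gas between two grounded
conducting walls at distance $R$. For every inverse temperature in the
stable range $0<\beta<2$ and every fugacity $z>0$, we prove that
$P(R,z)=\beta pR-2\beta\gamma+o(1)$ as $R\to\infty$, with
\[
 \beta\gamma=-\frac M4\Bigl(\sec\frac{\pi\xi}2+\tan\frac{\pi\xi}2-1\Bigr),
 \qquad \xi=\frac\beta{4-\beta}.
\]
Here $M$ is an explicit multiple of $z^{2/(4-\beta)}$. This is the surface
tension predicted by \v Samaj and Jancovici at zero electrode potential.
Equivalently, it is the boundary energy of the sine-Gordon model with zero
Dirichlet data.

An exact duality turns a deformation of the gas into a mean-field system.
At every finite width, $P$ is then determined by a strictly concave
entropy--energy problem. The first two terms of its wide-strip expansion
are evaluated through a Gauss hypergeometric function.
\end{abstract}

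\section{Introduction and main results}

The two-component plasma is the basic planar model of an electrolyte.
At a metal electrode each ion is attracted by its image, and the grand
potential acquires a term proportional to the length of the electrode.
Its coefficient is the surface tension. In 2001 \v Samaj and Jancovici
\cite{SJ} predicted this coefficient at all temperatures at which point
charges are stable. They relied on nonrigorous results from integrable field
theory. We derive their formula, at zero electrode potential, from the
Coulomb integrals themselves.

Let $G_R(w,w')=-\log|w-w'|+H_R(w,w')$ be the Dirichlet Green function of
the strip $\R\times(0,R)$. For $0<\beta<2$, the grand partition function of
unit charges in $A_T=(0,T)\times(0,R)$ is
\[
 \Xi_{R,T}(z)=\sum_{n\ge0}\frac{z^n}{n!}\sum_{\sigma\in\{\pm1\}^n}
 \int_{A_T^n}\exp\Bigl\{-\beta\sum_{i<j}\sigma_i\sigma_jG_R(w_i,w_j)
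 -\frac\beta2\sum_iH_R(w_i,w_i)\Bigr\}\dd w .
\]
The limit $P(R,z)=\lim_{T\to\infty}T^{-1}\log\Xi_{R,T}(z)$ exists by
Proposition~\ref{prop:basic}. Set
\[
 g=\frac\beta4,\qquad h=1-g,\qquad \xi=\frac gh,\qquad
 M_1=\frac{\Gamma(\xi/2)}{\sqrt\pi\,\Gamma((1+\xi)/2)},\qquad
 M=2M_1\Bigl(\frac{\pi z\Gamma(h)}{\Gamma(g)}\Bigr)^{1/(2h)}.
\]

\begin{theorem}[Exact surface tension]\label{thm:main}
Fix $0<\beta<2$ and $z>0$. As $R\to\infty$,
\[
 P(R,z)=\beta p\,R-2\beta\gamma+o(1),
\]
where
\begin{equation}\label{eq:main}
 \beta p=\frac{M^2}4\tan\frac{\pi\xi}2,\qquad
 \boxed{\;\beta\gamma=-\frac M4
 \Bigl(\sec\frac{\pi\xi}2+\tan\frac{\pi\xi}2-1\Bigr).\;}
\end{equation}
\end{theorem}

\begin{corollary}[Adsorption]\label{cor:ads}
The mean number of ions per unit length satisfies
\[
 z\partial_zP(R,z)=\frac{\beta p}h\,R-\frac{\beta\gamma}h+o(1).
\]
\end{corollary}

The theorem rests on an exact formula at finite width. Let
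$\Omega=\Z\times\R$, with counting measure times Lebesgue measure and points
$\bp=(l,\nu)$. Put $d=2$ on the line $l=0$ and $d=1$ elsewhere. With
$u=(|l|+i\nu)/2$, define
\begin{gather}
 \Lambda=\frac{RM}{\pi M_1},\qquad
 E_\Lambda(l,\nu)=-4h\log\frac\Lambda2
 -4\log\Bigl|\frac{\Gamma(u+g/2)}{\Gamma(u+1-g/2)}\Bigr|,\label{eq:E}\\
 \kappa(\tau)=\frac{2\sinh g\tau\,\sinh h\tau}{\sinh|\tau|},\qquad
 \chi(l,\nu)=\frac1{2\pi}\int_\R
 \bigl(\kappa(\tau)e^{-|l\tau|}-\mathbf 1_{l=0}\bigr)e^{i\nu\tau}\dd\tau.\notag
\end{gather}
Write $KL=L+\chi*L$, $S(L)=\pi^2/6-\operatorname{Li}_2(e^{-L})$ and
$S_d(L)=d^2S(L/d)$.

\begin{theorem}[Variational formula at every width]\label{thm:tba}
For all $R,z>0$, the equation
\begin{equation}\label{eq:tba}
 L=d\log\bigl(1+e^{-(E_\Lambda+\chi*L)/d}\bigr)
\end{equation}
has exactly one real solution in $L^1(\Omega)$, and
\[
 P(R,z)=\frac1{4R}\int_\Omega L .
\]
This solution is the unique maximizer of
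\begin{equation}\label{eq:F}
 \cF_\Lambda(L)=\int_\Omega S_d(L)-\ip L{E_\Lambda}-\tfrac12\ip L{KL}
\end{equation}
among nonnegative $L\in L^2(\Omega)$ with $\int L\log(2+|\bp|)<\infty$.
\end{theorem}

The argument has four steps.
\begin{enumerate}
\item The function $P$ is analytic in $z$, and $P/R$ is nonincreasing in $R$
(Section~\ref{sec:model}).
\item A $q$-deformation of the gas, placed in a suitable external field,
has the same partition function as a dual gas (Section~\ref{sec:dual}).
\item When the field varies slowly, the dual gas is of mean-field type.
This gives Theorem~\ref{thm:tba} (Section~\ref{sec:meanfield}).
\item The maximum of \eqref{eq:F} is computed to two orders as
$\Lambda\to\infty$. The second order comes from the different entropy on the
line $l=0$ (Section~\ref{sec:wide}).
\end{enumerate}

\subsection{Relation to earlier work}
Formula \eqref{eq:main} is \cite[Eqs.~(33) and (36)]{SJ} at zero electrode
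potential. It was obtained there from the integrable boundary sine-Gordon
model \cite{GZ} and from Bethe ansatz calculations in a lattice regularization
\cite{SS,LMSS}, and it was checked at high temperature and near collapse.
The value of $p$ and the relation between $M$ and $z$ were predicted in
\cite{Zam,ST}. The bulk term has to be determined on the way, but our
subject is the constant term. We know of no earlier proof of the formula for
$\gamma$ at any $\beta\in(0,2)$.

At the free-fermion point $\beta=2$ the double layer is solvable by
determinants, after a short-distance regularization \cite{CJ}. Rigorous work
on the sine-Gordon model at that point includes \cite{BW,BMR}. For $\beta<2$,
stability and thermodynamic limits go back to \cite{Fr,FP}.

Several ingredients are adapted from other settings.
Lemma~\ref{lem:exchange} is a case of the index identity for Aharony duality,
obtained by residues in \cite{HKP,HYY}; we include a derivation from
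Kajihara's transformation \cite{Kaj}. Proposition~\ref{prop:wave} carries over
to $\Z\times S^1$ the recursive wave functions of \cite{HR} and the Baxter
operator arguments of \cite{BDKK}. The resulting identity is of the kind
suggested by three-dimensional mirror symmetry \cite{IS}. The mean-field step
is modelled on the Nekrasov--Shatashvili limit and its Mayer expansion
\cite{NS,MY,Bou}. The log-gas on a circle was solved by diagonalizing its
Cauchy kernel in \cite{FLS}. A similar change of entropy under a reflection
appears for crosscap states in \cite{CK}.

\section{Model and normalization}\label{sec:model}

Throughout, $0<g<1/2<h<1$. A dilation shows that
\begin{equation}\label{eq:scale}
 P(R,z)=\frac\pi R\,P\bigl(\pi,(R/\pi)^{2h}z\bigr).
\end{equation}
For $R=\pi$, represent a charge $\sigma$ at $(\tau,\theta)$ by the point
$x=e^{-\tau+i\sigma\theta}\in\mathbb C^*$. The sum over charges becomes an
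integral over the full circle. By the Cauchy determinant, the Boltzmann
weight is
\begin{equation}\label{eq:W}
 W_n(x)=\prod_i\frac{|x_i|^{2g}}{|x_i-\bar x_i|^{2g}}
 \prod_{i<j}\Bigl|\frac{x_i-x_j}{x_i-\bar x_j}\Bigr|^{4g}
 =\Bigl|\det\frac{|x_ix_j|^{1/2}}{x_i-\bar x_j}\Bigr|^{2g}.
\end{equation}
Since $2g<1$,
\[
 W_n(x)\le\Pi_n(x):=\sum_{\varpi\in\mathfrak S_n}\prod_i
 \mathsf c(x_i,\bar x_{\varpi i})^{2g},\qquad
 \mathsf c(x,y)=\frac{|xy|^{1/2}}{|x-y|}.
\]
On a bounded range of $\tau$, the kernel $\mathsf c^{2g}$ is square integrable
in one variable, uniformly in the other, and $\mathsf c(x,\bar x)^{2g}$ is
integrable. Decomposing $\varpi$ into cycles gives $\int\Pi_n\le C^nn!$.
Use this with some $g'\in(g,1/2)$ and apply H\"older's inequality. The result is
\begin{equation}\label{eq:entire}
 \int W_n\le C^n(n!)^{g/g'},
\end{equation}
so $\Xi_{R,T}$ is entire.

\begin{proposition}\label{prop:basic}
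The limit $P(R,z)$ exists and is real analytic on $z\ge0$. Its Taylor
coefficients at $z=0$ are the limits of those of $T^{-1}\log\Xi_{R,T}$.
For $0\le z_1<z_2$, the ratio $[P(R,z_2)-P(R,z_1)]/R$ is nonincreasing in $R$.
\end{proposition}

\begin{proof}
Let $\phi$ be the Gaussian field with covariance $G_R$, extended by zero,
and let $\phi_r$ be its circle average of radius $r$. For a bounded
rectangle $A$ put
\[
 \mathcal M^r_A=2r^{-\beta/2}\int_A\cos(\sqrt\beta\,\phi_r(w))\dd w .
\]
Points within $2r$ of a wall contribute at most $O(r^{1-\beta/2})$,
deterministically, and may be dropped. The moments of $\mathcal M^r_A$ are
then integrals of Boltzmann weights of smeared charges. By Jensen's inequality,
such a weight is at most $C^n$ times the average of the true weight over the
circles. The same holds at a slightly larger $\beta$, which gives uniform
integrability. Together with \eqref{eq:entire}, this shows that
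$\mathcal M^r_A\to\mathcal M_A$ in $L^2$, with convergence of all exponential
moments, and that $\E e^{z\mathcal M_{A_T}}=\Xi_{R,T}(z)$.

\emph{Analyticity.} Take $R=\pi$. The sine modes of $\phi(\tau,\cdot)$ are
independent stationary Ornstein--Uhlenbeck processes with correlations
$e^{-j|\tau|}$, $j\ge1$. The joint law at $\tau=0$ and $\tau=1$ has a positive
density $\mathsf p$ with respect to the product law. By Mehler's formula and
$e^{-1}<1/2$, we have $\int\mathsf p^3<\infty$. Let $\mathsf T_z$ have kernel
\[
 \mathsf p\cdot\E\bigl[e^{z\mathcal M_{A_1}}\mid\phi(0,\cdot),\phi(1,\cdot)\bigr].
\]
Its squared Hilbert--Schmidt norm is at most
$(\int\mathsf p^3)^{1/2}\,\Xi_{\pi,1}(4\operatorname{Re}z)^{1/2}$, so it is an
entire family of compact operators. The Markov property gives
$\Xi_{\pi,T}=\ip1{\mathsf T_z^T1}$ for integer $T$. For real $z$ the kernel is
symmetric and positive. Hence the top eigenvalue is simple, strictly dominant
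and analytic, with a positive eigenfunction. Its logarithm is $P(\pi,z)$, and
the convergence is uniform in a complex neighbourhood of $z=0$.
Monotonicity in $T$ handles noninteger $T$.

\emph{Monotonicity.} We use the correlation inequality of Fr\"ohlich and Park
\cite{FP}. Tilt a centred Gaussian measure by
$\exp\int\cos\phi(f)\,\varrho(\mathrm df)$, with $\varrho$ finite and positive.
Then the expectation of $\cos\phi(f_0)$ is nondecreasing in $\varrho$, and
nonincreasing in the covariance regarded as a quadratic form.

The particle density $n_{R,A}(w)$ is the limit of
$2zr^{-\beta/2}\langle\cos\sqrt\beta\phi_r(w)\rangle$ against test functions.
It is continuous inside $A$, by the estimates leading to \eqref{eq:entire}.
The inequality shows that it increases with $A$, to a limit $n_R(\theta;z)$
that does not depend on $\tau$. Since
$z\partial_z\log\Xi_{R,T}=\int n_{R,A_T}$, monotone convergence gives
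\[
 P(R,z_2)-P(R,z_1)=\int_{z_1}^{z_2}\frac{\mathrm dz}z\int_0^Rn_R(\theta;z)\dd\theta .
\]
Enlarging the strip enlarges the covariance and so lowers the density.
For $t>1$, the interval $(-t\theta,t(R-\theta))$ contains
$(-\theta,R-\theta)$. Therefore $n_{tR}(t\theta;z)\le n_R(\theta;z)$, which
proves the last assertion.
\end{proof}

\section{An exact dual reformulation}\label{sec:dual}

Fix $q=e^{-\hbar}$ with $0<\hbar\le1$, and write
$(u)_\infty=\prod_{j\ge0}(1-uq^j)$. Let
\[
 \G=\{x=q^{m/2}\zeta:\ m\in\Z,\ |\zeta|=1\},\qquad
 \ip x\lambda=\zeta(x)^{m(\lambda)}\zeta(\lambda)^{m(x)}.
\]
Each circle in $\G$ has measure one. In this section, integrals over $\G^n$
include the factor $1/n!$. Put $\underline x=\prod x_i$ and $x^*=1/\bar x$.

For $-1\le\alpha<1$ let $r_\alpha=q^{(1-\alpha)/2}$, and define
\[
 T(x;\rho)=\frac{(qx/\rho)_\infty}{(\rho\bar x)_\infty},\qquad
 k_\alpha(x;t)=q^{\alpha m/2}\,T(x;r_\alpha t)\,T(\bar x;r_\alpha/t),\qquad
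 k_\alpha(x)=k_\alpha(x;1).
\]
Thus $k_\alpha(x;t)$ is the continuation of $k_\alpha$ under
$\zeta\mapsto\zeta/t$. Quasi-periodicity of $(u)_\infty(q/u)_\infty$ gives the
first identity below, and the second is immediate:
\begin{equation}\label{eq:refl}
 k_\alpha(x^{-1};t^{-1})=k_\alpha(x;t),\qquad T(x;\rho)\,T(\bar x;q/\rho)=1 .
\end{equation}
In particular $k_0=1$ and $k_{-1}(x)=|1-x|^2/|x|$. For $|\alpha|<1$ we have
$k_\alpha k_{-\alpha}=1$, and $k_\alpha$ is smooth, positive, invariant under
conjugation and comparable to $q^{\alpha|m|/2}$. For $0<\alpha<1$ put
$c_\alpha=(q^{1-\alpha})_\infty/(q^\alpha)_\infty$. Then $c_gc_h=1$.

\subsection{An exchange identity}
For $y\in\G^N$, $\alpha\in(0,1)^N$ and $\lambda\in\G$, set
\[
 J_n(\alpha,y,\lambda)=\int_{\G^n}\prod_{i<j}k_{-1}(x_i/x_j)
 \prod_{i,a}k_{\alpha_a}(x_i/y_a)\,\ip{\underline x}\lambda\dd x .
\]

\begin{lemma}\label{lem:exchange}
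Suppose that $n+n'=N$ and $\delta:=1-n+\sum_a\alpha_a\in(0,2)$. Then
\[
 J_n(\alpha,y,\lambda)=k_{1-\delta}(\lambda)\ip{\underline y}\lambda
 \prod_ac_{\alpha_a}^{-1}\prod_{a<b}k_{\alpha_a+\alpha_b-1}(y_a/y_b)\;
 J_{n'}(1-\alpha,y,\lambda^{-1}),
\]
and both integrals converge absolutely.
\end{lemma}

\begin{proof}
For $I\subset\{1,\dots,N\}$ with $|I|=n$, put
\[
 \Sigma_I(A,B;u)=\sum_{j\in\mathbb N_0^I}u^{|j|}
 \prod_{\substack{a<b\\a,b\in I}}\frac{A_aq^{j_a}-A_bq^{j_b}}{A_a-A_b}
 \prod_{a\in I}\prod_{b=1}^N\frac{(A_a/B_b;q)_{j_a}}{(qA_a/A_b;q)_{j_a}} .
\]
Kajihara's Euler transformation \cite[Theorem~1.1]{Kaj} states that, for
generic $A,B$ and $|u|,|u'|<1$,
\begin{equation}\label{eq:kaj}
 \Sigma_I(A,B;u)=\frac{(u')_\infty}{(u)_\infty}
 \Sigma_{I^c}\bigl(1/A,1/(qB);u'\bigr),\qquad u'=uq^{-n'}\prod_a\frac{A_a}{B_a}.
\end{equation}

The two integrands decay like $q^{\delta|m|/2}$ and $q^{(2-\delta)|m|/2}$ in
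each variable. Inverting $y$ and $\lambda$ changes neither side of the
identity. We may therefore assume that $l=m(\lambda)\le0$ and, by continuity,
that $y$ is generic. Write $r_a=r_{\alpha_a}$ and $r_a'=q^{1/2}/r_a$.

For fixed $m$, continue $\bar x$ as $\tilde x=q^{m/2}/\zeta$. On large circles
that avoid the poles, the integrand is $O(|\zeta|^{l-\delta})$. We may thus move
each $\zeta$-contour to infinity. As $m$ varies, the poles in $|\zeta|>1$ are
\[
 x=y_aq^{-j}/r_a,\qquad \tilde x=\bar y_ar_aq^{\tilde j},\qquad j,\tilde j\ge0.
\]
The shift $\tilde x\mapsto q\tilde x$ multiplies $k_\alpha$ by
$q^{\alpha/2}(1-r_\alpha\tilde x)/(1-q\tilde x/r_\alpha)$ and multiplies the
character by $1/\bar\lambda$. The shift $x\mapsto x/q$ is treated through
\eqref{eq:refl}. The residue sums converge geometrically. Terms in which two
variables have the same index $a$ cancel, by antisymmetry in $\tilde j$. Hence
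\begin{equation}\label{eq:res}
 J_n(\alpha,y,\lambda)=\sum_{|I|=n}C_I\,
 \Sigma_I\Bigl(r\bar y,\frac{\bar y}r;\frac{q^{\delta/2}}{\bar\lambda}\Bigr)
 \Sigma_I\Bigl(\frac ry,\frac1{ry};\frac{q^{\delta/2}}\lambda\Bigr),
\end{equation}
where
\[
 C_I=\prod_{a\in I}\Bigl[\frac{\ip{y_a}\lambda}{c_{\alpha_a}r_a^{l}}
 \prod_{b\ne a}k_{\alpha_b}(y_a/y_b;r_a)\Bigr]
 \prod_{\substack{a<b\\a,b\in I}}k_{-1}(y_a/y_b;r_a/r_b).
\]
The same formula applies to
$J_{n'}(1-\alpha,y,\lambda^{-1})=J_{n'}(1-\alpha,y^{-1},\lambda)$, with
$r'$, $2-\delta$ and $y^{-1}$ in place of $r$, $\delta$ and $y$. Call its
coefficients $C'$.

By \eqref{eq:kaj}, the two series indexed by $I$ equal the two dual series
indexed by $I^c$, multiplied by
\[
 \Bigl|\frac{(q^{1-\delta/2}/\lambda)_\infty}{(q^{\delta/2}/\lambda)_\infty}\Bigr|^2
 =q^{l(1-\delta)/2}k_{1-\delta}(\lambda).
\]
It remains to compute $C_I/C'_{I^c}$. The one-body factors give
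$q^{l(\delta-1)/2}\ip{\underline y}\lambda\prod c_{\alpha_a}^{-1}$.
For $v=y_a/y_b$, expansion into $T$-factors and \eqref{eq:refl} give
\[
 k_{\alpha_b}(v;r_a)\,k_{\alpha_a}(v^{-1};r_b)\,k_{-1}(v;r_a/r_b)
 =k_{\alpha_a+\alpha_b-1}(v)
 =\frac{k_{\alpha_b}(v;r_a)}{k_{1-\alpha_a}(v;r_b')} .
\]
The first equality treats pairs in $I$. Applied to the dual data, it also
treats pairs in $I^c$. The second treats $a\in I$, $b\notin I$. So every pair
contributes $k_{\alpha_a+\alpha_b-1}(y_a/y_b)$, whatever the set $I$.
\end{proof}

\subsection{Wave functions}
Let $\alpha\in\{g,h\}$ and $\alpha'=1-\alpha$. For $x\in\G^n$, $y\in\G^{n'}$
and $w,\lambda\in\G$, define
\begin{gather*}
 \omega_\alpha(x)=\prod_{i<j}(k_{-1}k_{1-2\alpha})^{1/2}(x_i/x_j),\qquad
 V^\alpha_w(x)=\prod_ik_\alpha(x_i/w),\\
 D^\lambda_\alpha(x,y)=c_\alpha^{(n+n')/2}\omega_\alpha(x)\omega_\alpha(y)
 \prod_{i,j}k_\alpha(x_i/y_j)\;\ip{\underline x/\underline y}\lambda .
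\end{gather*}
Denote this kernel and its operator by $Q^\lambda_\alpha$ if $n'=n$, and by
$N^\lambda_\alpha$ if $n'=n-1$. Put $Q_\alpha=Q^1_\alpha$. The kernel
$Q^\lambda_\alpha$ is Hermitian.

Let $F(t)=\#\{i:m(x_i)<t\}-\#\{j:m(y_j)<t\}$. Counting the pairs separated by
$t$ gives
\[
 |D^\lambda_\alpha(x,y)|\le C\,q^{\frac\alpha2\int F(F-n+n')\dd t}.
\]
Thus both kernels are bounded, and they decay exponentially when some $m(y_j)$
leaves the range of the $m(x_i)$. Both operators therefore preserve functions
of polynomial growth in the variables $m$. Since $\int F^2\ge\int|F|$, we also have
\begin{equation}\label{eq:QV}
 Q_\alpha(x,y)\le C_x\,V^\alpha_1(y).
\end{equation}

We have $\omega_g\omega_h=\prod k_{-1}$ and
$\omega_\alpha\prod k_{2\alpha-1}=\omega_{\alpha'}$. Lemma~\ref{lem:exchange},
with exponent $\alpha$ at the left variables and $\alpha'$ at the right ones,
therefore gives
\begin{equation}\label{eq:comm}
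 Q^\lambda_\alpha N^\mu_{\alpha'}=k_{\alpha'}(\mu/\lambda)\,N^\mu_{\alpha'}Q^\lambda_\alpha,
 \qquad
 N^\lambda_gN^\mu_h=k_{h-g}(\mu/\lambda)\,N^\mu_hN^\lambda_g .
\end{equation}
Here $\delta=\alpha$ in the first identity and $\delta=2g$ in the second.
For $x,\lambda\in\G^n$ put
\[
 \psi^\alpha_n(x,\lambda)=c_{\alpha'}^{n/2}\omega_{\alpha'}(\lambda)\,
 \bigl(N^{\lambda_n}_\alpha\cdots N^{\lambda_1}_\alpha1\bigr)(x).
\]

\begin{proposition}[Self-duality]\label{prop:wave}
The functions $\psi^g_n$ and $\psi^h_n$ coincide. Their common value $\Psi$
satisfies $\Psi(x,\lambda)=\Psi(\lambda,x)$ and
\begin{equation}\label{eq:cauchy}
 \int_{\G^n}\Psi(x,\lambda)\overline{\Psi(x,\sigma)}\,V^\alpha_w(x)\dd x
 =Q^w_{\alpha'}(\lambda,\sigma),\qquad\alpha\in\{g,h\}.
\end{equation}
\end{proposition}

\begin{proof}
The second relation in \eqref{eq:comm} and $N^\lambda_g1=c_gN^\lambda_h1$ give,
by induction,
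\begin{equation}\label{eq:rev}
 \psi^g_n(x;\lambda_1,\dots,\lambda_n)=\psi^h_n(x;\lambda_n,\dots,\lambda_1).
\end{equation}
The first relation then shows that both functions satisfy
\begin{equation}\label{eq:eig}
 Q^\mu_\alpha\,\psi(\cdot,\lambda)=V^{\alpha'}_\mu(\lambda)\,\psi(\cdot,\lambda),
 \qquad\alpha\in\{g,h\}.
\end{equation}
For $x=(x',w)$ and $\lambda=(\lambda',\mu)$, the definition can be written as
\begin{equation}\label{eq:rec}
 \psi^\alpha_n(x,\lambda)=\ip w\mu
 \frac{\omega_\alpha(x)}{\omega_\alpha(x')}
 \frac{\omega_{\alpha'}(\lambda)}{\omega_{\alpha'}(\lambda')}
 \bigl[Q^\mu_\alpha V^\alpha_w\psi^\alpha_{n-1}(\cdot,\lambda')\bigr](x').
\end{equation}

We first prove \eqref{eq:cauchy} with $\psi^\alpha_n$ in place of $\Psi$.
Call the integral $A_n(\lambda,\sigma)$, and write $\sigma=(\sigma',\mu')$.
The rearrangements below converge absolutely, since $V^\alpha_w$ decays
exponentially. Insert the definition of $\psi^\alpha_n(x,\lambda)$ and use
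\[
 V^\alpha_w(x)N^\mu_\alpha(x,y)=c_\alpha^{-1/2}\ip w\mu
 \frac{\omega_\alpha(y)}{\omega_\alpha(y,w)}\,Q^\mu_\alpha(x,(y,w)).
\]
By \eqref{eq:eig}, integrating $\overline{\psi^\alpha_n(x,\sigma)}$ against the
last kernel gives
$V^{\alpha'}_\mu(\sigma)\overline{\psi^\alpha_n((y,w),\sigma)}$.
Expand this function by \eqref{eq:rec}; the ratios of $\omega_\alpha$ cancel.
Now move $Q^{\mu'}_\alpha$ onto $\psi^\alpha_{n-1}(\cdot,\lambda')$ and use
\eqref{eq:eig} again. We obtain
\[
 A_n(\lambda,\sigma)=c_{\alpha'}\ip w{\mu/\mu'}
 \frac{\omega_{\alpha'}(\lambda)\omega_{\alpha'}(\sigma)}
      {\omega_{\alpha'}(\lambda')\omega_{\alpha'}(\sigma')}
 V^{\alpha'}_\mu(\sigma)V^{\alpha'}_{\mu'}(\lambda')\,A_{n-1}(\lambda',\sigma').
\]
The kernel $Q^w_{\alpha'}$ obeys the same recursion, so the two are equal.

The other assertions hold for $n=1$, where $\psi^\alpha_1=\ip x\lambda$.
Assume them for $n-1$. Then \eqref{eq:eig} also holds in the second set of
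variables. So in \eqref{eq:rec} we may replace multiplication by $V^\alpha_w$
with the operator $Q^w_{\alpha'}$ acting on $\lambda'$. It follows that
$\psi^g_n(x,\lambda)$ and $\psi^h_n(\lambda,x)$ are the same multiple of the
function obtained from $\Psi$ by applying $Q^\mu_g$ in $x'$ and $Q^w_h$ in
$\lambda'$, in the two possible orders. The order is immaterial. Indeed,
\eqref{eq:QV}, \eqref{eq:cauchy} and the Cauchy--Schwarz inequality bound
$\int Q_g(x',y)|\Psi(y,\sigma)|\dd y$ uniformly in $\sigma$.

Thus $\psi^g_n(x,\lambda)=\psi^h_n(\lambda,x)$. The right side is invariant under
permutations of $\lambda$, and \eqref{eq:rev} completes the induction.
\end{proof}

\begin{proposition}[Dual partition function]\label{prop:dual}
For $0<a<g\hbar$, put
\[
 v_a(x)=k_g(x)\,(q^{-g/2}e^{-a})^{m(x)},\qquad F_a(y)=k_h(y;q^{g/2}e^a).
\]
Then
\begin{equation}\label{eq:dual}
 Z_n(a):=\int_{\G^n}Q_g(x,\bar x)\prod_iv_a(x_i)\dd x
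 =c_h^n\int_{\G^n}\omega_h(\lambda)^2\prod_{i,j}F_a(\lambda_i\bar\lambda_j)
 \prod_ik_h(\lambda_i)\dd\lambda .
\end{equation}
\end{proposition}

\begin{proof}
The definition gives $\Psi(\bar x,\lambda)=\Psi(x,\lambda^*)$ and, for $|t|=1$,
$\Psi(x,t\lambda)=t^{m(\underline x)}\Psi(x,\lambda)$. Consider
\[
 \iint\Psi(x,t\lambda)\overline{\Psi(x,\lambda^*)}\,V^g_1(x)V^h_1(\lambda)\dd x\dd\lambda .
\]
It converges absolutely, by \eqref{eq:cauchy} and the Cauchy--Schwarz
inequality. Integrate in each order, using Proposition~\ref{prop:wave}. This gives
\[
 \int Q_g(x,\bar x)V^g_1(x)\,t^{m(\underline x)}\dd x
 =\int Q_h(t\lambda,\lambda^*)V^h_1(\lambda)\dd\lambda .
\]
Both sides continue holomorphically to $q^{g/2}<|t|<q^{-g/2}$. On the right,
the factor $k_h(ty)$ becomes $k_h(y;1/t)$. Take $t=q^{-g/2}e^{-a}$.
\end{proof}

\section{The mean-field limit}\label{sec:meanfield}

In this section $R=\pi$, and $P_n$ is the coefficient of $z^n$ in $P(\pi,z)$.
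Haar integrals no longer include $1/n!$. Estimates on power series are
understood coefficient by coefficient, and constants may depend on the order.

\subsection{Cluster coefficients}
Write $x=e^{-\tau+i\theta}$ on $\G$ as well, so that $\tau=m\hbar/2$.
Let $u_n$ and $u^q_n$ be the Ursell (connected) functions of $W_n$ and of
$W^q_n(x)=c_g^{-n}Q_g(x,\bar x)$. Put
\[
 P^q_n=\frac{c_g^n}{n!}\int_{\G^n\cap\{m_1=0\}}u^q_n .
\]

\begin{lemma}\label{lem:cluster}
For fixed $q$, $\lim_{a\downarrow0}a\,[z^n]\log\sum_jZ_j(a)z^j=P^q_n/n$.
Moreover,
\[
 \lim_{\hbar\downarrow0}\frac2\hbar\,(\pi\hbar c_h)^nP^q_n=P_n .
\]
\end{lemma}

\begin{proof}
For $|x|\le1$ and $|\alpha|<1$,
\begin{equation}\label{eq:kunif}
 k_\alpha(x)=|x|^\alpha\exp\Bigl\{2\operatorname{Re}\sum_{j\ge1}\frac{x^j}j\,
 \frac{\sinh(\alpha j\hbar/2)}{\sinh(j\hbar/2)}\Bigr\}
 =|x|^\alpha|1-qx|^{-2\alpha}e^{O(|x|)},
\end{equation}
uniformly in $\hbar$. Indeed, the ratio of hyperbolic sines equals
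$\alpha q^j+O(j\hbar e^{-cj\hbar})$. Summation by parts shows that the last
exponent is also $O(\hbar/|1-x|)$.

Extend $W^q_n$ as a step function of each $\tau_i$, on cells of length
$\hbar/2$. Then $W^q_n\to W_n$ almost everywhere. The function
$\mathsf d(x,y)=|x-y|+\hbar\max(|x|,|y|)$ satisfies the triangle inequality.
Removing a closest pair $(x_i,y_j)$ repeatedly gives
\[
 \frac{\prod_{i<j}\mathsf d(x_i,x_j)\mathsf d(y_i,y_j)}{\prod_{i,j}\mathsf d(x_i,y_j)}
 \le C\sum_\varpi\prod_i\mathsf d(x_i,y_{\varpi i})^{-1}.
\]
Moving a point within its cell changes $\mathsf d$ by a bounded factor.
Hence \eqref{eq:kunif} implies $W^q_n\le C\Pi_n$, uniformly in $\hbar$.

Suppose that the $\tau_i$ are split by a gap of length $D\ge1$. The pair
factors across the gap are $1+O(e^{-D})$, and Ursell functions vanish for
weights that factorize across it. Therefore
\[
 |u_n|+|u^q_n|\le C\,e^{-\operatorname{diam}(\tau)/n}\,\Pi_n .
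\]
The right side is integrable over $\{0<\tau_1<1\}$. By
Proposition~\ref{prop:basic} and translation invariance,
$P_n=\frac1{n!}\int_{0<\tau_1<1}u_n$. Haar measure on $\G$ corresponds to
$\mathrm d\tau\dd\theta/(\pi\hbar)$, so dominated convergence gives the second
assertion.

For the first, the coefficient in question is
$\frac{c_g^n}{n!}\int u^q_n\prod v_a(x_i)$. We have
$v_a=e^{-am}(1+O(q^{m/2}))$ for $m\ge0$, while $v_a$ decays exponentially as
$m\to-\infty$, uniformly for small $a$. It remains to use the exponential decay
of $u^q_n$ and $\sum_{m\ge0}e^{-nam}\sim1/(na)$.
\end{proof}

\subsection{The dual gas in a slowly varying field}
On $\G$, put $d=2$ for $m=0$ and $d=1$ otherwise, and let
\[
 \chi_q(x)=\sum_{j\in\Z}\bigl(\kappa(j\hbar/2)q^{|jm|/2}-\mathbf 1_{m=0}\bigr)\zeta^j .
\]

\begin{proposition}\label{prop:trees}
Let $L^q$ be the formal power series in $z$ determined by
\begin{equation}\label{eq:qtba}
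 L^q=d\log\bigl(1+(zk_h)^{2/d}e^{-\chi_q*L^q/d}\bigr).
\end{equation}
Then $\sum_nP^q_nz^n=\frac12\int_\G L^q$.
\end{proposition}

\begin{proof}
Fix $q$, and let $a\downarrow0$ on the right of \eqref{eq:dual}. Write
$\tO(1)$ for a quantity bounded by a power of $\log(1/a)$.

\emph{Step 1: a determinant and a weak interaction.}
We have $F_a(y^*)=F_a(y)$ and $F_a(\bar y)=\overline{F_a(y)}$. For $m\ge0$,
\[
 F_a(y)=q^{hm/2}\frac{(q^he^{-a}y)_\infty(qe^a\bar y)_\infty}
 {(e^{-a}y)_\infty(q^ge^a\bar y)_\infty}.
\]
In particular $\omega_h(\lambda)^2=\prod_{i\ne j}|F_0(\lambda_i/\lambda_j)|^{-1}$.
Define $B_a$ by
\[
 |F_a(y)|=\frac{|e^{-a}y|^{1/2}}{|1-e^{-a}y|}\,q^{(h-g)|m|/4}e^{B_a(y)}.
\]
It is smooth in $a$ near zero and in $\arg y$, with bounds uniform in $m$.
Also $B_0(y^*)=B_0(y)$ and $e^{B_0(1)}=c_g$. The first factor on the right is
unchanged under $(a,y)\mapsto(-a,y^*)$. Differentiating the logarithmic series of
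the $q$-products gives
\begin{equation}\label{eq:Bdot}
 \partial_aB_a(y)+\partial_aB_a(y^*)\big|_{a=0}=-\chi_q(y).
\end{equation}

Let $\operatorname{sg}\lambda=1$ if $|\lambda|\le1$ and
$\operatorname{sg}\lambda=-1$ otherwise. Put
\[
 \mathsf C(\lambda,\lambda')=\operatorname{sg}\lambda\,
 \frac{|e^{-a}\lambda\lambda'|^{1/2}}{1-e^{-a}\lambda\bar\lambda'},\qquad
 U_a(\lambda,\lambda')=B_a(\lambda\bar\lambda')-B_0(\lambda/\lambda').
\]
By the Cauchy determinant, the dual integrand, including $c_h^n$, equals
\[
 \det\bigl[\mathsf C(\lambda_i,\lambda_j)\bigr]\prod_ik_h(\lambda_i)\;
 e^{\sum_{i,j}U_a(\lambda_i,\lambda_j)}\;
 q^{\frac{h-g}4\sum_{i,j}(|m_i+m_j|-|m_i-m_j|)}.
\]
Since $h>g$, the last factor is $\E\prod_ie^{i\mathsf b(m_i)}$, where
$\mathsf b$ is the odd extension of a Brownian motion with variance
$\hbar(h-g)$ per unit time. Condition on $\mathsf b$, and call the resulting
generating series $Z_{\mathsf b}$.

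\emph{Step 2: cycles.} Expanding the determinant represents $Z_{\mathsf b}$ as
a gas of cycles $\gamma=(\lambda_1,\dots,\lambda_n)$. Their complex activity is
\[
 w(\mathrm d\gamma)=\frac{(-1)^{n-1}z^n}n\,e^{\sum_{i,j}U_a(\lambda_i,\lambda_j)}
 \prod_{i\in\Z/n}\mathsf C(\lambda_i,\lambda_{i+1})k_h(\lambda_i)
 e^{i\mathsf b(m_i)}\dd\lambda_i,
\]
and their pair factor is
$1+f(\gamma,\gamma')=\exp\{2\sum_{i,j}U_a(\lambda_i,\lambda'_j)\}$.

Call $\gamma$ balanced if $m_{i+1}=-m_i$ for every $i\in\Z/n$. Put
$\mathsf e(\gamma)=a+\max|\zeta_i-\zeta_j|$ for a balanced cycle, and
$\mathsf e(\gamma)=1$ otherwise. A link $\mathsf C$ is bounded if $m+m'\ne0$.
If $m+m'=0$, it is $O(1/(a+|\zeta-\zeta'|))$. An unbalanced cycle has a bounded
link. In a balanced cycle, $\mathsf e$ is at most a constant times the sum of
the denominators $a+|\zeta_i-\zeta_{i+1}|$, so it cancels one link in each term.
The remaining links form a path, and each integrates to $O(\log(1/a))$.
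Since $k_h$ is summable in $m$,
\begin{equation}\label{eq:count}
 \int\mathsf e\dd|w|=\tO(1),\qquad \int\mathrm d|w|=a^{-1}\tO(1).
\end{equation}

The function $U_0$ is smooth and changes sign under $*$ in either argument.
Its sum over a balanced cycle therefore vanishes when all the phases
$\zeta_i$ agree. Taylor's formula and \eqref{eq:Bdot} now give
\begin{equation}\label{eq:f}
 f(\gamma,\gamma')=-a\,nn'\,\bar\chi(\lambda_1,\lambda'_1)
 +O(\mathsf e(\gamma)\mathsf e(\gamma')),\qquad
 \bar\chi(\lambda,\lambda')=\tfrac12[\chi_q(\lambda/\lambda')+\chi_q(\lambda\bar\lambda')].
\end{equation}
On a balanced cycle the phases $e^{i\mathsf b}$ cancel. The other smooth
factors may be evaluated at equal $\zeta_i$, with relative error
$O(\mathsf e)$. The integral of $\prod|e^{-a}|^{1/2}(1-e^{-a}\zeta_i/\zeta_{i+1})^{-1}$
over $\zeta_2,\dots,\zeta_n$ is $e^{-na/2}/(1-e^{-na})$. Consequently, the
marginal of $a\,w$ in $\lambda_1$ is $w_n(\lambda)\dd\lambda$, up to $a\tO(1)$ in
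total variation, where
\[
 w_n=\frac{(zk_h)^n}{n^2}\times
 \begin{cases}(-1)^{n-1},&m=0,\\(-1)^{n/2-1},&m\ne0,\ n\text{ even},\\
 0,&m\ne0,\ n\text{ odd}.\end{cases}
\]

\emph{Step 3: only trees remain.} In the Mayer expansion of
$\log Z_{\mathsf b}$ over connected graphs of cycles, split each edge as in
\eqref{eq:f}. Suppose that error edges touch $j>0$ of the $r$ vertices. By
\eqref{eq:count}, these $j$ vertices cost $\tO(1)$, and each other vertex costs
$a^{-1}\tO(1)$. Connectivity forces at least $r-j$ main edges, each of size
$O(a)$. Such a term is therefore $\tO(1)$. So is a graph with only main edges
that is not a tree.

Thus $\log Z_{\mathsf b}=a^{-1}\mathcal T+\tO(1)$, uniformly in $\mathsf b$.
Here $\mathcal T$ is the exponential generating series of trees with vertex
weights $w_n(\lambda)\dd\lambda$ and edge weights $-nn'\bar\chi$. It does not
depend on $\mathsf b$. Exponentiating and averaging gives
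$\log\E Z_{\mathsf b}=a^{-1}\mathcal T+\tO(1)$.

Lemma~\ref{lem:cluster} now shows that $\sum P^q_nz^n=z\partial_z\mathcal T$.
The operator $z\partial_z$ marks a root with weight $n$. Removing the root gives
\[
 z\partial_z\mathcal T=\int_\G\varrho,\qquad
 \varrho=\sum_nn\,w_n\,e^{-n\chi_q*\varrho}.
\]
We have replaced $\bar\chi$ by $\chi_q$ because $\varrho$ is invariant under $*$.
Summing the logarithmic series shows that $2\varrho$ satisfies \eqref{eq:qtba}.
\end{proof}

\subsection{The limiting equation}
Put $\ell(t)=-\log(1-e^{-t})$, $\Phi(t)=\operatorname{Li}_2(e^{-t})$ and
$\Phi_d(t)=d^2\Phi(t/d)$. Then $S'=\ell$, the function $S$ is increasing and
strictly concave, and
\begin{equation}\label{eq:young}
 S_d(L)\le\Phi_d(t)+tL\qquad(t,L\ge0),
\end{equation}
with equality at $L=d\,\ell(t/d)$. The kernel $\chi$ is bounded and uniformly
continuous in $\nu$. The Fourier multiplier of $K$ is
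\[
 \frac{\cosh\tau-\cosh((h-g)\tau)}{\cosh\tau-\cos\theta}\in[0,1],
\]
so $0\le K\le1$ on $L^2(\Omega)$. Finally,
$e^{-E_\Lambda}\asymp(1+|\bp|)^{-4h}$. Since $h>1/2$, the function
$e^{-E_\Lambda/d}$ is integrable, even with a logarithmic weight.

\begin{proof}[Proof of Theorem~\ref{thm:tba}]
By \eqref{eq:scale}, we may take $R=\pi$. Then $e^{-E_\Lambda}=(zf_0)^2$, where
\[
 f_0=\frac{\pi\Gamma(h)}{\Gamma(g)}
 \Bigl|\frac{\Gamma(u+g/2)}{\Gamma(u+1-g/2)}\Bigr|^2 .
\]
An integrable solution of \eqref{eq:tba} satisfies
$0<L\le Ce^{-E_\Lambda/d}$. The equation can be rewritten as
\begin{equation}\label{eq:EL}
 S_d'(L)=E_\Lambda+KL .
\end{equation}
By strict concavity, such a solution is unique and is the unique maximizer of
$\cF_\Lambda$.

For existence we need an a priori bound on an interval $0<z\le z_0$. Let $\eta$
be supported on $l=0$, with Fourier transform $Ar^2e^{-r^2\tau^2}$, where
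$r\ge1$. Since $\kappa(\tau)\asymp\min(|\tau|,1)$, we have $|K\eta|\le CA$
everywhere and $K\eta\ge cA$ for $|\bp|\le cr$. Choose first $A$ and then $r$ so
large that $t:=E_\Lambda+K\eta-1\ge1$ for all $z\le z_0$. Pair \eqref{eq:EL}
with $L$. Then use $LS_d'(L)\le S_d(L)$, inequality \eqref{eq:young}, and
$\ip L{KL}\ge\ip L{K\eta}-\frac14\ip\eta{K\eta}$. The result is
\[
 \int L\le\int\Phi_d(t)+\tfrac14\ip\eta{K\eta}\le C(z_0).
\]

The right side of \eqref{eq:tba} is a compact map of $L^1(\Omega)$, analytic in
$L$ and in $z\ge0$. At a solution, the linearized equation is
$v+D\,\chi*v=0$, with $D=1-e^{-L/d}\in(0,1)$. Pairing it with $v/D$ gives
\[
 \int(D^{-1}-1)v^2+\ip v{Kv}=0,
\]
so $v=0$. By the Fredholm alternative, the implicit function theorem and the
a priori bound, the solution $L=0$ at $z=0$ continues analytically to all $z\ge0$.

It remains to compare Taylor coefficients. In \eqref{eq:qtba}, replace $z$ by
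$\pi\hbar c_hz$, and put $\lambda=q^{l/2}e^{i\hbar\nu/2}$ with
$|\nu|\le2\pi/\hbar$. Haar measure becomes $\hbar/(4\pi)$ times the measure on
$\Omega$. Convergence of the $q$-gamma function, together with
\eqref{eq:kunif}, gives
\[
 \pi\hbar c_hk_h(\lambda)\to f_0(l,\nu),\qquad
 \pi\hbar c_hk_h(\lambda)\le Cf_0(l,\nu).
\]
Also, $\hbar\chi_q/(4\pi)$ is a uniformly bounded Riemann sum converging to
$\chi$. By induction on the order, the coefficients of $L^q$ converge to those
of $L$ and are dominated by $Cf_0^{2/d}$. Lemma~\ref{lem:cluster} and
Proposition~\ref{prop:trees} therefore give
\[
 P_n=\frac1{4\pi}[z^n]\int_\Omega L .
\]
Both $P(\pi,z)$ and $\int L$ are analytic on $[0,\infty)$, so the identity holds
for all $z$.
\end{proof}

Let $\cW(\Lambda)=\max\cF_\Lambda$. It is convex in $\log\Lambda$, with
continuous subgradient $4h\int L$. Hence
\begin{equation}\label{eq:PW}
 P(R,z)=\frac{\Lambda\,\cW'(\Lambda)}{16hR}.
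\end{equation}

\section{The wide-strip limit and its evaluation}\label{sec:wide}

From now on $\bp=(x,\nu)$ ranges over $\R^2$. Functions on $\Omega$ are regarded
as measures on the vertical lines $x\in\Z$. A hat denotes the Fourier transform
in $\nu$. For a measure $\rho$ on $\R^2$, define
\begin{align*}
 \widehat{K_\infty\rho}(x,\tau)&=2gh|\tau|\int e^{-|\tau||x-x'|}\hat\rho(\mathrm dx',\tau),\\
 \|\rho\|^2&=\int_\R\frac{\mathrm d\tau}{2\pi}\,2gh|\tau|\iint e^{-|\tau||x-x'|}
 \hat\rho(\mathrm dx,\tau)\overline{\hat\rho(\mathrm dx',\tau)} .
\end{align*}
The corresponding scalar product is $(\rho,\rho')=\int K_\infty\rho\dd\rho'$.
We have $\Delta K_\infty\rho=4gh\,\partial_\nu^2\rho$, and $K_\infty$ commutes
with dilations. On densities, $K_\infty$ has multiplier at most $4gh$.

Put $\mathsf m(\tau)=\kappa(\tau)/(2gh|\tau|)$. Since
$\mathsf m^{-1}=gh\tau(\coth g\tau+\coth h\tau)$,
\begin{equation}\label{eq:m}
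 \ip L{KL}=\|\mathsf m^{1/2}L\|^2,\qquad
 0\le\mathsf m^{-1}-1\le C\min(\tau^2,|\tau|).
\end{equation}

Extend $E_\Lambda$ to $\R^2$ by replacing $l$ with $x$ in \eqref{eq:E}. It is
continuous, harmonic for $x\ne0$, and of logarithmic growth. The integral
representation of the digamma function gives
\[
 \log\frac{\Gamma(u+g/2)}{\Gamma(u+1-g/2)}+h\log u
 =\int_0^\infty e^{-2u\tau}\Bigl(\frac{\sinh h\tau}{\sinh\tau}-h\Bigr)\frac{\mathrm d\tau}\tau .
\]
Therefore
\begin{equation}\label{eq:eta0}
 E_\Lambda=4h\log\frac{|\bp|}\Lambda+K_\infty\eta_0,\qquad
 \hat\eta_0(\tau)=\frac{2\pi}{gh\tau^2}\Bigl(h-\frac{\sinh h\tau}{\sinh\tau}\Bigr),
\end{equation}
where $\eta_0$ is supported on $x=0$ and $\|\mathsf m^{-1/2}\eta_0\|<\infty$.

\subsection{The continuum maximizer}
Let $s=1/(4h)=(1+\xi)/4$ and $A=\pi\xi M_1/4$. For $t\ge0$ put
\[
 X(t)=Ae^{st}(1-e^{-t})\,{}_2F_1\bigl(\tfrac12,1-\tfrac\xi2;2;1-e^{-t}\bigr),
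 \qquad Y=X'/s .
\]
The hypergeometric equation becomes
\begin{equation}\label{eq:ode}
 X'=sY,\qquad Y'=s\Bigl(1+\frac{4gh}{e^t-1}\Bigr)X .
\end{equation}
Both functions increase, $X(0)=0$, and $Y_0:=Y(0)>0$. Gauss's connection formula
gives the following expansion at infinity, which may be differentiated:
\begin{equation}\label{eq:conn}
 X=e^{st}+C_-e^{-st}+O(e^{(s-1)t}),\qquad
 C_-=\frac{A\,\Gamma(-2s)}{\sqrt\pi\,\Gamma(1-\xi/2)}
 =-\frac{2A^2}{\pi\xi s}\tan\frac{\pi\xi}2 .
\end{equation}

The ellipses $\bp=(X(t)\cos\theta,Y(t)\sin\theta)$, $t>0$, foliate the complement
of the segment $\mathcal I=\{0\}\times[-Y_0,Y_0]$. Define a continuous function
$\epsilon$ by $\epsilon=t$ on these ellipses and $\epsilon=0$ on $\mathcal I$.
Let $\mathfrak a$ be the arcsine law on $[-Y_0,Y_0]$, and put
\[
 v(\nu)=\frac\pi g\Bigl(\int|\nu-\nu'|\,\mathfrak a(\mathrm d\nu')-|\nu|\Bigr),\qquad
 \rho=\ell(\epsilon)\dd\bp+v(\nu)\,\delta_0(\mathrm dx)\dd\nu .
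\]
The function $v$ is nonnegative, Lipschitz and supported on $[-Y_0,Y_0]$.

\begin{lemma}\label{lem:cont}
We have $\|(1+|\tau|)^{1/2}\rho\|<\infty$ and
\[
 K_\infty\rho=\epsilon-4h\log|\bp|,\qquad
 |\rho|:=\rho(\R^2)=\pi^2M_1^2\tan\frac{\pi\xi}2 .
\]
Moreover, $\Phi(\epsilon)$ and $\partial_x\Phi(\epsilon)$ are integrable, and
\[
 \cW_2:=\int\Phi(\epsilon)\dd\bp+\tfrac12\|\rho\|^2=2h|\rho| .
\]
\end{lemma}

\begin{proof}
The Jacobian of the parametrization is $J=X'Y\cos^2\theta+XY'\sin^2\theta$.
It is comparable to $\cos^2\theta+t$ for $t\le1$ and to $e^{2st}$ for $t\ge1$.
Also
\[
 \epsilon_x=Y\cos\theta/J,\qquad \epsilon_\nu=X\sin\theta/J .
\]
Since $2s<1$, it follows that $\ell(\epsilon)$ belongs to $L^2$ and is integrable
with a logarithmic weight. Likewise $\Phi(\epsilon)$ and
$\partial_x\Phi(\epsilon)$ are integrable. The derivative
$\partial_\nu\ell(\epsilon)$ belongs to $L^2$, because $\ell'X$ is bounded near
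$t=0$ and $\int J^{-1}\dd\theta=O(t^{-1/2})$ there. Together with $v\in H^1$,
this proves the norm bound. It also shows that $K_\infty\rho$ is a bounded
continuous function of $x$ with values in $L^2(\mathrm d\nu)$.

Let $F=\epsilon-4gh\,\ell(\epsilon)$. By \eqref{eq:ode},
$\epsilon_x\dd\nu-F_\nu\dd x=s^{-1}\dd\theta$ off $\mathcal I$. Both $\epsilon_x$
and $F_\nu$ are locally integrable distributional derivatives. For a test
function $f$, therefore,
\[
 \int(\epsilon_xf_x+F_\nu f_\nu)\dd\bp
 =\frac1s\int\mathrm df\wedge\mathrm d\theta
 =-\frac1s\int_0^{2\pi}f(0,Y_0\sin\theta)\dd\theta .
\]
Since $4gh\,v''=(2\pi/s)(\mathfrak a-\delta_0)$, this says that
\[
 \Delta(\epsilon-4h\log|\bp|)=4gh\,\partial_\nu^2\rho .
\]
By \eqref{eq:conn}, $\epsilon-4h\log|\bp|$ tends to zero at infinity. Its
difference from $K_\infty\rho$ is a tempered harmonic function, hence a
polynomial. The behaviour on vertical lines forces this polynomial to vanish.

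Next, \eqref{eq:ode} gives $(Y^2-X^2)'=2gXY/(e^t-1)$, and \eqref{eq:conn} gives
$Y^2-X^2\to-4C_-$. The set $\{\epsilon<t\}$ has area $\pi XY$. Hence
\[
 \int\ell(\epsilon)\dd\bp=\int_0^\infty\frac{\pi XY}{e^t-1}\dd t
 =\frac\pi{2g}(-4C_--Y_0^2),\qquad \int v=\frac{\pi Y_0^2}{2g}.
\]
Thus $|\rho|=-2\pi C_-/g$, which is the stated value.

Finally, let $\rho_t$ be $t^2$ times the image of $\rho$ under $\bp\mapsto t\bp$,
and let $\rho_t^{\rm ac}$ be the density of its absolutely continuous part.
By \eqref{eq:young} and the formula for $K_\infty\rho$,
\[
 \int S(\rho_t^{\rm ac})-4h\int\log|\bp|\dd\rho_t-\tfrac12\|\rho_t\|^2
 \le\int\Phi(\epsilon)+(\rho_t,\rho)-\tfrac12\|\rho_t\|^2\le\cW_2 .
\]
Equality holds at $t=1$, because $\epsilon=0$ on $\mathcal I$. By scaling, the
left side is $t^2(\cW_2-4h|\rho|\log t)$. Its derivative at $t=1$ must vanish,
so $\cW_2=2h|\rho|$.
\end{proof}

\subsection{Matching bounds to second order}

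\begin{proposition}\label{prop:two}
As $\Lambda\to\infty$,
\[
 \cW(\Lambda)=\cW_2\Lambda^2+\cW_1\Lambda+o(\Lambda),\qquad
 \cW_1=\int_\R(\Phi_2-\Phi)(\epsilon(0,\nu))\dd\nu .
\]
\end{proposition}

\begin{proof}
Put $\epsilon_\Lambda(\bp)=\epsilon(\bp/\Lambda)$. By \eqref{eq:eta0} and
Lemma~\ref{lem:cont},
\begin{equation}\label{eq:pot}
 \epsilon_\Lambda-E_\Lambda=K_\infty(\rho_\Lambda-\eta_0).
\end{equation}
The bound \eqref{eq:m}, the weighted norm bound for $\rho$ and dominated
convergence give
\[
 \|\mathsf m^{-1/2}\rho_\Lambda\|^2=\Lambda^2\|\rho\|^2+o(\Lambda).
\]
The family $\Lambda^{-1}\mathsf m^{-1/2}\rho_\Lambda$ is bounded and its
frequencies concentrate at $\tau=0$, so it tends weakly to zero. The same is
true without the multiplier. In particular,
\begin{equation}\label{eq:weak}
 (\rho_\Lambda,\eta_0)=o(\Lambda),\qquad
 \|\mathsf m^{-1/2}(\rho_\Lambda-\eta_0)\|^2=\Lambda^2\|\rho\|^2+o(\Lambda).
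\end{equation}

\emph{Upper bound.} Apply \eqref{eq:young} with $t=\epsilon_\Lambda$ to the
maximizer $L$. By \eqref{eq:m} and \eqref{eq:pot},
\begin{align*}
 \cW(\Lambda)&\le\int_\Omega\Phi_d(\epsilon_\Lambda)
 +(L,\rho_\Lambda-\eta_0)-\tfrac12\|\mathsf m^{1/2}L\|^2\\
 &\le\Lambda\sum_{l\in\Z}\mathcal H(l/\Lambda)+\Lambda\cW_1
 +\tfrac12\|\mathsf m^{-1/2}(\rho_\Lambda-\eta_0)\|^2,
\end{align*}
where $\mathcal H(x)=\int\Phi(\epsilon(x,\nu))\dd\nu$. This function is
continuous and belongs to $W^{1,1}(\R)$. By the Riemann--Lebesgue lemma for
periodic functions,
\[
 \sum_l\mathcal H(l/\Lambda)-\Lambda\int\mathcal H
 =\int\mathcal H'(x)\bigl(\{\Lambda x\}-\tfrac12\bigr)\dd x\longrightarrow0 .
\]
With \eqref{eq:weak}, this gives the upper bound.

\emph{Lower bound.} Let $\mathsf B$ sweep a measure onto $\Z\times\R$ by harmonic
measure in the unit strips:
\[
 \widehat{\mathsf B\varrho}(l,\tau)=\int
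 \frac{\sinh((1-|x-l|)_+\tau)}{\sinh\tau}\,\hat\varrho(\mathrm dx,\tau).
\]
This operator preserves positivity, mass and the integral of $E_\Lambda$.
It sends Lebesgue measure to the constant function $1$ on $\Omega$. For each
$\tau$ it is the orthogonal projection onto measures on $\Z$ for the form
$e^{-|\tau||x-x'|}$. Hence it does not increase $\|\cdot\|$.

Write $\epsilon^0=\epsilon(0,\cdot)$ and
\[
 \eta^*(t)=2\ell(t/2)-\ell(t)=\log\coth(t/4).
\]
Let $\eta$ be smooth and compactly supported in $|\nu|>Y_0$, with
$0\le\eta\le\eta^*(\epsilon^0)$. Let $\eta_\Lambda$ be the measure with density
$\eta(\nu/\Lambda)$ on $x=0$; its norm does not depend on $\Lambda$.
Take $\varrho=\rho_\Lambda+\eta_\Lambda$ and the admissible trial function
$L=\mathsf B\varrho$. Then $\ip L{KL}\le\|\varrho\|^2$. Using \eqref{eq:pot} and
\eqref{eq:weak}, we obtain
\begin{align}
 -\ip L{E_\Lambda}-\tfrac12\ip L{KL}
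 &\ge-\int\epsilon_\Lambda\dd\varrho+\tfrac12\|\rho_\Lambda\|^2
 -\tfrac12\|\eta_\Lambda\|^2-(\varrho,\eta_0)\notag\\
 &=\Lambda^2\Bigl(\tfrac12\|\rho\|^2-\int\epsilon\,\ell(\epsilon)\Bigr)
 -\Lambda\int\eta\,\epsilon^0+o(\Lambda).\label{eq:low1}
\end{align}

Let $L^{\rm ac}=\mathsf B(\ell(\epsilon_\Lambda))$. Jensen's inequality gives
$\int_\Omega S(L^{\rm ac})\ge\Lambda^2\int S(\ell(\epsilon))$. For every $\nu$,
\[
 L^{\rm ac}(0,\Lambda\nu)\longrightarrow\ell(\epsilon^0(\nu))\in(0,\infty].
\]
This follows from continuity of $\epsilon$, integrability of $\ell(\epsilon)$,
and the exponential tails of harmonic measure in a strip. Now
$L\ge L^{\rm ac}+\eta_\Lambda$, the functions $S_d$ are increasing, and
$S_2\ge S$. Fatou's lemma on the line $x=0$ gives
\begin{equation}\label{eq:low2}
 \int_\Omega S_d(L)\ge\Lambda^2\int S(\ell(\epsilon))
 +\Lambda\int\bigl[S_2(\ell(\epsilon^0)+\eta)-S(\ell(\epsilon^0))\bigr]\dd\nu+o(\Lambda).
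\end{equation}

Add \eqref{eq:low1} and \eqref{eq:low2}. By the equality case of
\eqref{eq:young}, the coefficient of $\Lambda^2$ is $\cW_2$. The coefficient of
$\Lambda$ is the integral of
\[
 S_2(\ell(\epsilon^0)+\eta)-S(\ell(\epsilon^0))-\eta\,\epsilon^0 .
\]
For $|\nu|\le Y_0$ this equals $\pi^2/2=(\Phi_2-\Phi)(0)$. For $|\nu|>Y_0$ it is
nonnegative and increases to $(\Phi_2-\Phi)(\epsilon^0)$ as
$\eta\uparrow\eta^*(\epsilon^0)$. Monotone convergence completes the proof.
\end{proof}

\subsection{Evaluation of the wall term}

\begin{lemma}\label{lem:wall}
We have
\[
 \cW_1=8\pi hM_1\Bigl(\sec\frac{\pi\xi}2+\tan\frac{\pi\xi}2-1\Bigr).
\]
\end{lemma}

\begin{proof}
We have $(\Phi_2-\Phi)'=-\eta^*$, and the set $\{\epsilon^0<t\}$ has length
$2Y(t)$. Put $c=\frac12-s=(1-\xi)/4$. Integration by parts and the substitution
$y=e^{-t}$ give
\[
 \cW_1=2\int_0^\infty Y\eta^*\dd t
 =\frac2s\int_0^\infty\frac{X(t)\dd t}{2\sinh(t/2)}
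 =8hA\int_0^1y^{c-1}\,{}_2F_1\bigl(\tfrac12,1-\tfrac\xi2;2;1-y\bigr)\dd y .
\]
The hypergeometric series has positive terms, so it can be integrated termwise.
The last integral equals
\[
 \sum_{n\ge0}\frac{(1/2)_n(1-\xi/2)_n}{(n+1)!\,(c)_{n+1}}
 =\frac4\xi\Bigl[{}_2F_1\bigl(-\tfrac12,-\tfrac\xi2;c;1\bigr)-1\Bigr]
 =\frac4\xi\Bigl[\frac{\Gamma(c)\Gamma(1-c)}{\Gamma(\frac12+c)\Gamma(\frac12-c)}-1\Bigr],
\]
by Gauss's summation formula. The gamma ratio is
$\cot\pi c=\sec(\pi\xi/2)+\tan(\pi\xi/2)$. Finally, $4A/\xi=\pi M_1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:ads}]
We use an elementary Tauberian fact. Suppose that $f(t)/t$ is nonincreasing and
that $\int_1^tf=bt+o(t)$. Then $f(t)\to b$. Indeed, for $k>1$,
\[
 \frac{k^2-1}{2k^2}\,f(kt)\le\frac1t\int_t^{kt}f\le\frac{k^2-1}2\,f(t).
\]
Let $t\to\infty$ and then $k\downarrow1$.

Fix $z$, so that $\Lambda$ is proportional to $R$. By
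Proposition~\ref{prop:basic} and \eqref{eq:PW}, the ratio
$\cW'(\Lambda)/\Lambda$ is nonincreasing. Apply the Tauberian fact to
$f=\cW'-2\cW_2\Lambda$, using Proposition~\ref{prop:two}. This gives
$\cW'=2\cW_2\Lambda+\cW_1+o(1)$. Therefore
\[
 P(R,z)=\frac{|\rho|\Lambda^2}{4R}+\frac{\cW_1\Lambda}{16hR}+o(1).
\]
Lemmas~\ref{lem:cont} and \ref{lem:wall}, with $\pi M_1\Lambda=MR$, give
\eqref{eq:main}.

For the corollary, \eqref{eq:scale} gives $2h\,z\partial_zP=\partial_R(RP)$.
By Proposition~\ref{prop:basic}, $R^{-1}z\partial_zP$ is nonincreasing in $R$.
Apply the Tauberian fact to $f(R)=\partial_R(RP)-2\beta pR$. By the theorem,
$b=-2\beta\gamma$.
\end{proof}

\section{Scope and further questions}

Theorem~\ref{thm:main} covers the whole stable range of temperatures and all
fugacities, with the same fugacity for the two species. The prediction in
\cite{SJ} also allows a potential difference $\varphi$ between the electrode and
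the bulk, that is, fugacities $ze^{\pm\beta\varphi}$. That extension is not
proved here. In the coordinates of \eqref{eq:W} it produces a discontinuous
function of $\arg x$, to which \eqref{eq:cauchy} does not apply. The ideal
dielectric wall of \cite{Sam} is likewise outside our argument.

The surface tension has been defined through a slab. Identifying it with the
perimeter coefficient in a general smooth container would require a separate
locality estimate. We also obtain no rate for the remainder in
Theorem~\ref{thm:main}. Since \eqref{eq:tba} is exact at every width, a finer
analysis of that equation could give the Casimir term of order $1/R$ and the
exponentially small corrections beyond it.

\begin{thebibliography}{99}\small
\bibitem{BW} R.~Bauerschmidt and C.~Webb, The Coleman correspondence at the free
fermion point, \emph{J. Eur. Math. Soc.} 26 (2024).
\bibitem{BDKK} N.~Belousov, S.~Derkachov, S.~Kharchev and S.~Khoroshkin, Baxter
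operators in Ruijsenaars hyperbolic system II, III, IV, arXiv:2303.06382,
arXiv:2307.16817, arXiv:2308.07619.
\bibitem{BMR} N.~Berestycki, S.~Mason and L.~Rey, Massive holomorphicity of
near-critical dimers and sine-Gordon model, arXiv:2603.06498.
\bibitem{Bou} J.-E.~Bourgine, Confinement and Mayer cluster expansions,
arXiv:1402.1626.
\bibitem{CK} J.~Caetano and S.~Komatsu, Crosscap states in integrable field
theories and spin chains, \emph{J. Stat. Phys.} 187 (2022).
\bibitem{CJ} F.~Cornu and B.~Jancovici, The electrical double layer: a solvable
model, \emph{J. Chem. Phys.} 90 (1989), 2444.
\bibitem{FLS} P.~Fendley, F.~Lesage and H.~Saleur, Solving 1D plasmas and 2D
boundary problems using Jack polynomials and functional relations,
\emph{J. Stat. Phys.} 79 (1995), 799.
\bibitem{Fr} J.~Fr\"ohlich, Classical and quantum statistical mechanics in one and
two dimensions: two-component Yukawa and Coulomb systems,
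\emph{Comm. Math. Phys.} 47 (1976), 233.
\bibitem{FP} J.~Fr\"ohlich and Y.~M.~Park, Correlation inequalities and the
thermodynamic limit for classical and quantum continuous systems,
\emph{Comm. Math. Phys.} 59 (1978), 235.
\bibitem{GZ} S.~Ghoshal and A.~B.~Zamolodchikov, Boundary $S$ matrix and boundary
state in two-dimensional integrable quantum field theory,
\emph{Int. J. Mod. Phys. A} 9 (1994), 3841.
\bibitem{HR} M.~Halln\"as and S.~Ruijsenaars, Joint eigenfunctions for the
relativistic Calogero--Moser Hamiltonians of hyperbolic type I,
\emph{Int. Math. Res. Not.} (2014).
\bibitem{HKP} C.~Hwang, H.-C.~Kim and J.~Park, Factorization of the 3d
superconformal index, arXiv:1211.6023.
\bibitem{HYY} C.~Hwang, P.~Yi and Y.~Yoshida, Fundamental vortices, wall-crossing,
and particle-vortex duality, arXiv:1703.00213.
\bibitem{IS} K.~Intriligator and N.~Seiberg, Mirror symmetry in three dimensional
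gauge theories, \emph{Phys. Lett. B} 387 (1996), 513.
\bibitem{Kaj} Y.~Kajihara, Euler transformation formula for multiple basic
hypergeometric series of type $A$ and some applications,
\emph{Adv. Math.} 187 (2004), 53. The formula is restated in Y.~Kajihara and
M.~Noumi, arXiv:math/0306219, Section~2.
\bibitem{LMSS} A.~LeClair, G.~Mussardo, H.~Saleur and S.~Skorik, Boundary energy
and boundary states in integrable quantum field theories,
\emph{Nucl. Phys. B} 453 (1995), 581.
\bibitem{MY} C.~Meneghelli and G.~Yang, Mayer-cluster expansion of instanton
partition functions and thermodynamic Bethe ansatz, arXiv:1312.4537.
\bibitem{NS} N.~Nekrasov and S.~Shatashvili, Quantization of integrable systems
and four dimensional gauge theories, arXiv:0908.4052.
\bibitem{Sam} L.~\v Samaj, Surface tension of an ideal dielectric--electrolyte
boundary: exactly solvable model, arXiv:cond-mat/0101044.
\bibitem{SJ} L.~\v Samaj and B.~Jancovici, Surface tension of a metal--electrolyte
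boundary: exactly solvable model, \emph{J. Stat. Phys.} 103 (2001), 717;
arXiv:cond-mat/0010359.
\bibitem{ST} L.~\v Samaj and I.~Trav\v enec, Thermodynamic properties of the
two-dimensional two-component plasma, \emph{J. Stat. Phys.} 101 (2000), 713.
\bibitem{SS} S.~Skorik and H.~Saleur, Boundary bound states and boundary bootstrap
in the sine-Gordon model with Dirichlet boundary conditions,
\emph{J. Phys. A} 28 (1995), 6605.
\bibitem{Zam} Al.~B.~Zamolodchikov, Mass scale in the sine-Gordon model and its
reductions, \emph{Int. J. Mod. Phys. A} 10 (1995), 1125.
\end{thebibliography}
\end{document}
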